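\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\gl}{{\mathfrak l}}
\newcommand{\qbar}{{\overline{\Q}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\n}{\mathrm{n}}
\newcommand{\rer}{\bar\rho_\lambda}

\begin{document}

\title[Isogenies of QM-abelian surfaces]{Rational isogenies of prime degree\\ of modular QM-abelian surfaces}
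\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an analogue of Mazur's isogeny theorem for abelian surfaces of $\GL_2$-type over $\Q$ whose geometric endomorphism algebra is a quaternion division algebra. The degree of a rational isogeny of prime degree is $2$, $3$, $7$, $43$ or $67$. For an explicit set of quaternion algebras of density one it is $2$ or $3$. There is no hypothesis on the order of endomorphisms or on its field of definition. The main tool is a formal immersion argument on Shimura curves, carried out at CM points in place of cusps.
\end{abstract}

\maketitle

\section{Modular abelian surfaces with quaternionic multiplication}

For a number field $k\subset\qbar$ write $G_k=\Gal(\qbar/k)$, and for an abelian surface $A/k$ write $\End^0_k(A)=\End_k(A)\otimes\Q$.

\begin{definition}
An abelian surface $A/\Q$ is a {\em QM-surface} if $B=\End^0_\qbar(A)$ is a quaternion division algebra over $\Q$. It is {\em modular} if, in addition, $F=\End^0_\Q(A)$ is a quadratic field.
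\end{definition}

We let $D$ be the discriminant of $B$ and $L$ the smallest field over which all the endomorphisms of $A$ are defined. The order $\End_\qbar(A)\subset B$ is arbitrary. By \cite{Ri4} and \cite{KW}, a modular QM-surface is isogenous to the surface attached to a newform of weight $2$ with coefficient field $F$. For each prime $\lambda$ of $F$ it has a two-dimensional representation $\rho_\lambda$ of $G_\Q$, whose semisimplified reduction we call $\rer$.

By the theorem of Jacobson and Ohta, these representations have large image for almost all $\lambda$. Dieulefait and Rotger \cite{DR} showed how to bound the exceptional primes of a given surface, starting from its primes of bad reduction and some traces of Frobenius. We consider two questions about all surfaces at once:

\begin{enumerate}
\item Which primes are degrees of rational isogenies of QM-surfaces?
\item For which $\lambda$ can $\rer$ be reducible?
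\end{enumerate}

For elliptic curves over $\Q$ the answer is Mazur's theorem \cite{Ma}. In our setting $D$ and $L$ both vary, and the moduli curves have no cusps.

Jordan \cite{Jo} and Arai--Momose \cite{AM} studied isogeny characters when the endomorphisms are defined over a fixed number field. Their bounds depend on that field, and they leave aside the imaginary quadratic fields of class number one, which will be exactly the fields that matter here. Rotger \cite{Ro} found restrictions on the primes of $D$ that are unramified in $F$; see also \cite{BFGR}. Laga, Schembri, Shnidman and Voight \cite{LSSV} proved that, when the order is maximal, only $2$ and $3$ can be the orders of rational {\em points} of prime order. Both primes occur on modular surfaces.

Very recently Turcas \cite{Tu} deduced Serre's uniformity for elliptic curves from the Bombieri--Lang conjecture, proofs of which have been announced by Alp\"oge (see \cite[\S1.4]{Tu}) and by OpenAI \cite{Op}. The bounds obtained or announced in this way are ineffective or extremely large. We make no use of them.

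\begin{theorem}\label{main}
Let $A/\Q$ be a modular QM-surface with a rational subgroup of prime order $\ell$. Then
$$\ell\in\{2,3,7,43,67\}.$$
Moreover:
\begin{enumerate}
\item If $\ell>3$, then $L=\Q(\sqrt{-\ell})$ and $\ell$ splits in $F$.
\item If $D$ has a prime factor $p\equiv1\pmod 3$ and $D\neq 3p$, then $\ell\in\{2,3\}$.
\end{enumerate}
\end{theorem}

The hypothesis in (2) holds for a set of discriminants of density one. The first step of the proof does not require $A$ to be modular, and gives the following.

\begin{theorem}\label{any}
Let $A/\Q$ be any QM-surface. There is at most one odd prime $\ell$ such that $A$ has a rational subgroup of order $\ell$. This prime satisfies $\ell\equiv3\pmod4$ and $\sqrt{-\ell}\in L$.
\end{theorem}

Over $L$, the surface $A$ is isogenous to a surface $A'$ with an action of a maximal order $\cO\subset B$. For $\ell\nmid D$ we have $T_\ell(A')=U_\ell\oplus U_\ell$, where $U_\ell$ is a $G_L$-module of rank two over $\Z_\ell$.

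\begin{corollary}\label{image}
Let $A/\Q$ be a modular QM-surface, let $\ell\nmid D$ and let $\lambda\mid\ell$.
\begin{enumerate}
\item If $\ell\notin\{2,3,7,43,67\}$, then $\rer$ is absolutely irreducible.
\item If $\ell>67$, then either $\rer$ is induced from a quadratic field or the image of $G_L$ in $\GL(U_\ell)$ contains $\SL_2(\Z_\ell)$.
\end{enumerate}
\end{corollary}

We know no example with $\ell=7$, $43$ or $67$ and we expect none, but we have not been able to exclude them for every $D$. We do not bound the dihedral primes.

The plan of the proof is Mazur's: first the isogeny character, then class number one, together with a formal immersion into a quotient of rank zero. The use of Gross vectors on a dual graph to reach such a quotient goes back to Parent \cite{Pa} and Parent--Yafaev \cite{PY}. The new difficulty is to separate that quotient from the $\ell$-old forms modulo $\ell$, for all $D$ simultaneously. We do so with a product of two theta series of weight one.

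Section 2 relates inertia groups to the field $L$ and proves theorem \ref{any}. Section 3 determines the isogeny character and reduces the problem to six primes. Section 4 contains the formal immersion argument. Section 5 locates the moduli point of $A$ on the Shimura curve and completes the proofs.

\section{The action of inertia and the field of the endomorphisms}

Let $A/\Q$ be a QM-surface. It has potentially good reduction everywhere. Each $\sigma\in G_\Q$ acts on $B$ as conjugation by an element $\gamma_\sigma\in B^*/\Q^*$ of finite order. As in \cite{DR}, put
$$\varepsilon(\sigma)=\mathrm{sign}\,\n(\gamma_\sigma),$$
where $\n$ is the reduced norm. This is a character of $\Gal(L/\Q)$. If $\varepsilon(\sigma)=-1$, then $\Q(\gamma_\sigma)$ is a real quadratic field $\Q(\sqrt m)$. The only non-trivial torsion element of $\Q(\sqrt m)^*/\Q^*$ is $\sqrt m$, so $\gamma_\sigma=\sqrt m$.

\begin{lemma}\label{odd}
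The character $\varepsilon$ is odd. If $A$ is modular, then $F=\Q(\sqrt m)$ with $m>1$ square-free, $L=\Q(\sqrt d)$ is imaginary quadratic with character $\varepsilon$, and $B\simeq(\frac{d,m}{\Q})$.
\end{lemma}

{\em Proof: } This is known (cf.\ \cite{BFGR}), and we recall the argument. The space $H=H_1(A(\C),\Q)$ is free of rank one over $B$. Complex conjugation acts on it as $\gamma\beta$, where $\gamma\in B^*$ induces its action on $B$ and $\beta\in\End_B(H)\simeq B^{\mathrm{op}}$. The element $\beta$ anticommutes with the complex structure, which lies in $\End_B(H)\otimes\R\simeq\M_2(\R)$. So $\beta$ has trace zero and $\beta^2$ is a positive rational number. It is not a square, because $B$ is a division algebra. Since $\gamma^2=\beta^{-2}$, we get $\n(\gamma)<0$.

If $A$ is modular, all the $\gamma_\sigma$ lie in $F^*/\Q^*$. This gives the assertions on $F$ and $L$. Choose $\mu\in B^*$ anticommuting with $\sqrt m$. Then $\sqrt m$ and $\sqrt d\,\mu$ are anticommuting $\Q$-rational endomorphisms of $\mathrm{Lie}(A)$. Hence $(\frac{m,d\mu^2}{\Q})$ is split and $B=(\frac{m,\mu^2}{\Q})\simeq(\frac{m,d}{\Q})$. $\Box$

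\medskip
Let $k$ be a number field such that $\End_k^0(A)=F=\Q(\sqrt m)$ is real quadratic, with $m$ square-free. Then $V_\ell(A)$ is free of rank two over $F\otimes\Q_\ell$, and the determinant of the action of $G_k$ is the cyclotomic character. Let $t(\sigma)\in\cO_F\otimes\Z_\ell$ be the trace. An element $\mu$ as above is $F$-semilinear and satisfies $\mu^\sigma=\varepsilon(\sigma)\mu$. So the conjugate of $t(\sigma)$ is $\varepsilon(\sigma)t(\sigma)$, that is,
\begin{equation}\label{twist}
t(\sigma)\in\Z_\ell\ \text{ if }\varepsilon(\sigma)=1,\qquad t(\sigma)\in\Z_\ell\sqrt m\ \text{ if }\varepsilon(\sigma)=-1 .
\end{equation}

Suppose that $\sigma$ is an inertia element, or a lift of Frobenius, at a place $v\nmid\ell$. It acts through an $F$-linear endomorphism of the potential good reduction at $v$ \cite{ST}. Therefore $t(\sigma)$ lies in $\cO_F$ and does not depend on $\ell$, and (\ref{twist}) holds with $\Z$ in place of $\Z_\ell$. For a lift of Frobenius we have $t(\sigma)^2\leq4\,\mathrm Nv$. An inertia element acts with finite order and determinant one, so (\ref{twist}) gives the following.

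\begin{lemma}\label{orders}
Let $\sigma\in G_k$ be an inertia element at $v\nmid\ell$. If $\varepsilon(\sigma)=1$, its eigenvalues on $V_\ell(A)$ have order $1,2,3,4$ or $6$. If $\varepsilon(\sigma)=-1$, they have order $4$, or order $8$ with $m=2$, or order $12$ with $m=3$.
\end{lemma}

\begin{proposition}\label{parity}
Let $A/\Q$ be a QM-surface, $\ell$ an odd prime, and $\alpha:G_\Q\to\overline\F_\ell^{\,*}$ a character occurring as a subquotient of $A[\ell]\otimes\overline\F_\ell$. Then $\ell\equiv3\pmod4$ and $\varepsilon$ is ramified at $\ell$. If $\alpha$ takes values in $\F_\ell^*$, then $\varepsilon$ is the character of $\Q(\sqrt{-\ell})$.
\end{proposition}

{\em Proof: } Let $p\neq\ell$ and let $\sigma\in I_p$ satisfy $\varepsilon(\sigma)=-1$. We apply lemma \ref{orders} over the subfield of $L$ fixed by $\sigma$. It shows that
\begin{equation}\label{four}
\text{the order of $\alpha(\sigma)$ is divisible by $4$.}
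\end{equation}
Write $\varepsilon=\prod\varepsilon_p$ as a Dirichlet character. Choose $\sigma\in I_p$ mapping to $-1\in\Z_p^*\subset\Gal(\Q^{\mathrm{ab}}/\Q)$. Then $\alpha(\sigma)^2=1$, so (\ref{four}) forces $\varepsilon_p(-1)=1$ for all $p\neq\ell$. As $\varepsilon$ is odd, $\varepsilon_\ell(-1)=-1$. This is the first assertion.

It follows that $\F_\ell^*$ has no element of order $4$. If $\alpha$ takes values in $\F_\ell^*$, then (\ref{four}) shows that $\varepsilon$ is unramified outside $\ell$. $\Box$

\medskip
Since $\varepsilon$ depends only on $A$, theorem \ref{any} follows.

\section{The isogeny character}

In this section $A$ is a modular QM-surface, $\ell\geq5$, and $\alpha:G_\Q\to\F_\ell^*$ is a subquotient of $A[\ell]$. These hypotheses are preserved by isogenies over $\Q$ and by quadratic twists. In particular we may assume that $\End_\Q(A)=\cO_F$.

Let $\kappa$ be the mod $\ell$ cyclotomic character. For some $\lambda\mid\ell$ we have
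$$\rer=\alpha\oplus\kappa\alpha^{-1}.$$
By proposition \ref{parity}, $\ell\equiv3\pmod4$, $L=\Q(\sqrt{-\ell})$ and $B\simeq(\frac{-\ell,m}{\Q})$. Hence:
\begin{equation}\label{disc}
\text{a prime $p\ne\ell$ divides $D$ if and only if $p\mid m$ and $p$ is inert in $L$.}
\end{equation}
If $\ell$ splits in $F$, then $\ell\nmid D$. In that case $D\mid m$, and so $m$ is composite.

\begin{lemma}\label{atl}
Assume that $m>3$ or that $\ell\equiv19\pmod{24}$. For $p\neq\ell$, the group $I_\ell$ acts on $V_p(A)$ through a cyclic group generated by an element $u$ with $u^2=-1$ and $\varepsilon(u)=-1$. Every lift of Frobenius at $\ell$ has trace zero. In particular $A$ is potentially supersingular at $\ell$.
\end{lemma}

{\em Proof: } By lemma \ref{orders} the action of $I_\ell$ is tame, hence cyclic, and $\varepsilon$ factors through it. As $\varepsilon$ is ramified at $\ell$, a generator $u$ has $\varepsilon(u)=-1$. A lift of Frobenius conjugates $u$ to $u^\ell$, so $t(u^\ell)=t(u)$.

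If $u$ had order $8$ or $12$, then $m\leq3$, so $\ell\equiv19\pmod{24}$ and $t(u^\ell)=-t(u)\neq0$. Thus $u^2=-1$. Now $u^\ell=-u$, so a lift of Frobenius anticommutes with $u$ and has trace zero. $\Box$

\begin{proposition}\label{char}
We have $\alpha^2=\kappa\varepsilon\psi$, where $\psi$ is a Dirichlet character with $\psi^3=1$ that is unramified at $\ell$. If $\ell$ does not split in $F$, then $\psi=1$.
\end{proposition}

{\em Proof: } Define $\psi$ by this formula. Since $\varepsilon=\kappa^{(\ell-1)/2}$ and $\ell\equiv3\pmod 4$, its values are squares in $\F_\ell^*$. So $\psi$ has odd order, and by lemma \ref{orders} its cube is unramified outside $\ell$.

Suppose that $\ell$ is inert or ramified in $F$. If $\varepsilon(\sigma)=-1$, then $t(\sigma)$ mod $\lambda$ lies in $\F_\ell\cap\F_\ell\sqrt m=0$. This says that $\alpha^2(\sigma)=-\kappa(\sigma)$, or $\psi(\sigma)=1$. Such elements generate $G_\Q$, so $\psi=1$.

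Suppose that $\ell$ splits in $F$. By lemma \ref{atl}, $A$ has good supersingular reduction over the extension $k$ of degree $4$ of $\Q_\ell^{\mathrm{nr}}$. Thus $\alpha|_{G_k}$ comes from a group scheme of order $\ell$ that is neither \'etale nor multiplicative. By \cite[\S3.4]{Ra}, $\alpha|_{G_k}=\phi^j$ with $0<j<4$, where $\phi$ is the fundamental character of level one of $k$ and $\phi^4=\kappa|_{G_k}$.

On the other hand $\alpha|_{I_\ell}$ is a power of $\kappa$, so $j$ is even. Hence $j=2$ and $\psi$ is trivial on $G_k$. Having odd order, $\psi$ is unramified at $\ell$. Then $\psi^3$ is everywhere unramified, and so it is trivial. $\Box$

\medskip
For $p\neq\ell$ the group $\rho_\lambda(I_p)$ has order prime to $\ell$, and $\alpha$ is faithful on it. After twisting $A$ by the quadratic character $\alpha^{(\ell-1)/2}$ we may, and do, assume that $\alpha$ has odd order. Then, for $p\neq \ell$,
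\begin{equation}\label{inertia}
\rho_\lambda(I_p)\text{ has order $3$ if $\psi$ ramifies at $p$, and is trivial otherwise.}
\end{equation}

\begin{proposition}\label{six}
We have $\ell\in\{7,19,43,67,163\}$. If $\ell=7$, then $\psi\neq1$.
\end{proposition}

{\em Proof: } Let $p<\ell/4$ be a prime that splits in $L$, and let $\sigma$ be a lift of Frobenius at $p$. Then $t(\sigma)\in\Z$ and
$$t(\sigma)^2\equiv p\,(2+\psi(\sigma)+\psi(\sigma)^{-1})\equiv 4p\text{ or }p\pmod\ell .$$
Since $t(\sigma)^2\leq4p<\ell$, this makes $p$ a square, which is absurd. So all primes below $\ell/4$ are inert in $L$. Every ideal class contains an ideal of norm at most $\sqrt{\ell/3}<\ell/4$, and hence $L$ has class number one. By the theorem of Heegner, Baker and Stark, $\ell\in\{7,11,19,43,67,163\}$.

If $\psi=1$, then $A$ has good reduction outside $\ell$ by (\ref{inertia}), and it is tamely ramified at $\ell$. Its newform has trivial character and level dividing $\ell^2$. All such newforms of level dividing $49$ or $121$ have rational coefficients \cite{Cr}. So $\psi\neq1$ for $\ell=7$ and $\ell=11$. For $\ell=11$ this is impossible, as $3\nmid10$. $\Box$

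\medskip
Note that $19$, $43$, $67$ and $163$ are all congruent to $19$ modulo $24$. We need two more facts, on the $2$-torsion and on the primes where $\psi$ ramifies.

\begin{lemma}\label{two}
Assume that $\ell\geq19$ and that $D$ is odd. Let $\nu\mid2$ be a prime of $F$. Then $\bar\rho_\nu$ has image $\GL_2(\F_2)\simeq S_3$, and its sign character is $\varepsilon$. In particular $G_L$ acts on $A'[2]$ through a group of order $3$.
\end{lemma}

{\em Proof: } The prime $2$ is inert in $L$, so $m$ is odd by (\ref{disc}) and $\sqrt m\equiv1\pmod\nu$. By (\ref{twist}) the traces of $\bar\rho_\nu$ lie in $\F_2$. Thus $\bar\rho_\nu$ can be realized in $\GL_2(\F_2)$. Let $\delta$ be its sign character.

A cubic Dirichlet character is unramified at $2$, so $A$ has good reduction there. The trace of Frobenius is $a_2=b\sqrt m$ with $b\in\Z$ and $mb^2\leq8$. We claim that $b=0$. Otherwise $b=\pm1$ and $m\in\{3,5,7\}$. Since $m$ is then prime, $\ell$ does not split in $F$, so $\psi=1$. This gives $a_2\equiv0\pmod\lambda$, which is false.

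By Fontaine's theorem \cite[Thm.~2.6]{Ed}, $\bar\rho_\nu$ is absolutely irreducible on the decomposition group at $2$, and $I_2$ acts through a group of order $3$. So $\delta$ is non-trivial and unramified at $2$. By (\ref{inertia}) it is unramified outside $\ell$. Hence $\delta=\varepsilon$.

The restriction of $\bar\rho_\nu$ to $G_L$ has image of order $3$ and is irreducible over $\F_2$. It has the same characteristic polynomials as $U_2/2U_2$, so the two are isomorphic. $\Box$

\begin{lemma}\label{cubic}
\begin{enumerate}
\item If $D$ has a prime factor $p\equiv1\pmod3$ and $D\neq3p$, then $\psi=1$.
\item If $\ell=19$ or $163$, then $\psi(\ell)=1$.
\end{enumerate}
\end{lemma}

{\em Proof: } We may assume that $\psi\neq1$. Then $\ell$ splits in $F$ and $D\mid m$. Let $\zeta$ be a primitive cube root of unity.

We first study a prime $p\equiv1\pmod3$ at which $\psi$ ramifies. Let $u$ generate $\rho_\lambda(I_p)$ and let $\sigma$ be a lift of Frobenius. As $u^p=u$, they commute. So the eigenvalues $\beta,\beta'$ of $\sigma$ can be ordered in such a way that
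$$t_i:=t(\sigma u^i)=\zeta^i\beta+\zeta^{-i}\beta',\qquad\beta\beta'=p .$$
It follows that $t_0^2+t_0t_1+t_1^2=3p$. If $p$ is inert in $L$, the $t_i$ lie in $\Z\sqrt m$, so $m\mid3p$. Since $D$ is composite,
\begin{equation}\label{3p}
\text{if $p$ is inert in $L$, then } D=m=3p .
\end{equation}

(1) Let $p\equiv 1\pmod 3$ divide $D$, and let $\psi$ ramify at $p'$. If $p'\neq p$, then $I_{p'}\subset G_L$ yields an element of order $3$ and reduced trace $-1$ in the division algebra $\End_B(V_p(A))$. This is impossible, because $\zeta\in\Q_p$. So $p'=p$. This prime is inert in $L$ by (\ref{disc}), and (\ref{3p}) gives $D=3p$.

(2) Here $\ell\equiv1\pmod9$, so the $3$-component of $\psi$ is trivial at $\ell$. It remains to show that $\ell$ is a cube modulo every prime $p\equiv1\pmod3$ at which $\psi$ ramifies.

Such a prime splits in $L$. Otherwise $D$ is odd by (\ref{3p}), and lemma \ref{two} says that $\bar\rho_\nu(\sigma)$ is a transposition. But it commutes with the $3$-cycle $\bar\rho_\nu(u)$.

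Thus the $t_i$ are integers, so that $\beta\in\Z[\zeta]$ and $\beta'=\bar\beta$. Modulo a prime above $\lambda$ we have $\beta/\bar\beta\equiv\psi(\sigma)^{\pm1}$. Hence $\beta\equiv\zeta^j\bar\beta$, for some $j$, modulo one prime of $\Z[\zeta]$ above $\ell$. By conjugation the congruence holds modulo $\ell$.

The cubic residue symbol $(\zeta/\ell)_3$ is trivial because $\ell\equiv1\pmod9$. So $(\beta/\ell)_3=(\bar\beta/\ell)_3=(\beta/\ell)_3^{-1}$, and this symbol equals $1$. By cubic reciprocity $(\ell/\beta)_3=1$, as required. $\Box$

\section{Rational points near CM points on Shimura curves}

In this section $\ell\in\{19,43,67,163\}$, $L=\Q(\sqrt{-\ell})$ and $\gl=(\sqrt{-\ell})$. We let $B$ be any indefinite division quaternion algebra split by $L$, with discriminant $D$ and maximal order $\cO$. Let $M$ be the prime-to-$\ell$ part of $D$. Then $M>1$, and every prime factor of $M$ is inert in $L$.

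Let $X/\Q$ be the coarse moduli curve of pairs $(A',C)$, where $A'$ is an abelian surface with an action of $\cO$ and $C$ is an $\cO$-stable subgroup of order $\ell^2$. If $\ell\nmid D$, this is the curve $X_0^D(\ell)$. If $\ell\mid D$, then $C$ is the kernel of the two-sided prime of $\cO$ above $\ell$, and $X=X^D$.

\subsection{The reduction at $\ell$}\label{red}

Put $W=W(\F_{\ell^2})$. We recall the facts that we need. For $\ell\nmid D$ they come from \cite{DeRa} and \cite{Bu}. For $\ell\mid D$ they come from the theorem of \v Cerednik and Drinfeld \cite{BC}. See also \cite{JL}, \cite{Ri2} and \cite{Ri3}.

\medskip\noindent
{\bfseries A.} The curve $X$ has a semistable model $\cX/\Z_\ell$. If $\ell\nmid D$, the nodes of the special fibre are its supersingular points. If $\ell\mid D$, every point of $\cX(\F_\ell)$ is a node. At a node, $C$ is the kernel of Frobenius. The involution $w_\ell$, given by dividing by $C$, acts on the nodes as Frobenius and interchanges the branches.

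\medskip\noindent
{\bfseries B.} The set $\Sigma$ of nodes is the set of ideal classes of a hereditary order of discriminant $M\ell$ in a definite quaternion algebra. That algebra has discriminant $M\ell$ if $\ell\nmid D$, and $M$ if $\ell\mid D$. The order $R_e$ attached to $e\in\Sigma$ is the ring of $\cO$-linear endomorphisms of the corresponding surface.

Let $\T=\Z_\ell[T_n:\ell\nmid n]$ be the abstract Hecke algebra of level $M$ without $T_\ell$. It acts on $\Z_\ell[\Sigma]$ by Brandt matrices, on $M_2(\Gamma_0(M))$ as usual, and on $X$ by correspondences, with $T_p=w_p$ for $p\mid M$. These actions are compatible with the Jacquet--Langlands correspondence.

\medskip\noindent
{\bfseries C.} Let $\Lambda\subset W[\Sigma]$ be the group of cycles of the dual graph. If $\ell\nmid D$, it consists of the divisors of degree zero. If $\ell\mid D$, it is the common kernel of the two degeneracy maps to the Brandt module of level $M$.

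Taking residues on the annuli above the nodes gives a $\T$-linear map
$$\Res:H^0(\cX_W,\omega_{\cX/W})\longrightarrow\Lambda .$$
It is surjective, because it is so modulo $\ell$. After inverting $\ell$, its kernel is the $\ell$-old subspace. This subspace is the sum of two copies of $H^0(X^D,\Omega^1)$ if $\ell\nmid D$, and it is zero if $\ell\mid D$.

\medskip\noindent
{\bfseries D.} Suppose that $e$ is represented by a surface over $\F_\ell$ and that $R_e^*=\{\pm1\}$. Then the completed local ring of $\cX$ at $e$ is the universal deformation ring. Over $W$ it is $W[[x,y]]/(xy-\ell)$, and the universal subgroup $C$ is as follows.
\begin{itemize}
\item If $\ell\nmid D$, then $x$ and $y$ can be defined over $\Z_\ell$. We have $C=C_0\times C_0$, where $C_0$ is the Oort--Tate scheme $Z^\ell=xZ$.
\item If $\ell\mid D$, then the Frobenius of $W$ interchanges $x$ and $y$ up to units. The group $C$ is a Raynaud $\F_{\ell^2}$-vector scheme \cite{Ra} with equations $Z_0^\ell=x'Z_1$, $Z_1^\ell=y'Z_0$, where $x'/x$ and $y'/y$ are units.
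\end{itemize}
In the second case, $x$ and $y$ are the two components of the action of a uniformizer of $\cO\otimes\Z_\ell$ on the Lie algebra. They agree with the Raynaud parameters up to units because both pairs present the module of invariant differentials of $C$.

\subsection{A theta series which is not old modulo $\ell$}

Fix a node $e$ such that $R_e$ contains $\cO_L$. Put $\vartheta(z)=\sum_{a\in\cO_L}q^{a\bar a}$.

\begin{lemma}\label{order}
We have $R_e=\cO_L\oplus\cO_Lj$, where $j^2=-M$ and $ja=\bar aj$ for $a\in L$. Consequently $R_e^*=\{\pm1\}$. For $\ell\nmid n$, the coefficient of $e$ in $T_ne$ is the $n$-th Fourier coefficient of
$$\Theta(z)=\tfrac12\,\vartheta(z)\,\vartheta(Mz).$$
\end{lemma}

{\em Proof: } At each prime $p$ the order $R_e\otimes\Z_p$ has the form $\cO_{L,p}\oplus\cO_{L,p}j_p$, with $j_p$ orthogonal to $L$ and $v_p(j_p^2)=v_p(M)$. For $p\nmid M\ell$ this holds because the order is $\End_{\Z_p}(\cO_{L,p})$. For $p\mid M$ it is the usual description of the maximal order of a division algebra. For $p=\ell$, there is only one order of discriminant $\ell$ containing $\cO_{L,\ell}$, and an order of the stated form has that discriminant.

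The result follows because $L$ has class number one and $M>1$. $\Box$

\begin{proposition}\label{hecke}
There is an element $T\in\T$ which annihilates $M_2(\Gamma_0(M),\Q_\ell)$ and such that the coefficient of $e$ in $Te$ is a unit of $\Z_\ell$.
\end{proposition}

{\em Proof: } Suppose not. Then the linear form
$$T\mapsto(\text{coefficient of $e$ in $Te$})\bmod\ell$$
factors through the image of $\T$ in $\End\,M_2(\Gamma_0(M),\Q_\ell)$. This image is free over $\Z_\ell$, so the form lifts to a $\Z_\ell$-valued one. By the duality between modular forms and Hecke operators, there is $f\in M_2(\Gamma_0(M),\Q_\ell)$ with
$$a_n(f)\in\Z_\ell,\qquad a_n(f)\equiv a_n(\Theta)\pmod\ell\qquad\text{for all $n$ prime to $\ell$.}$$

Recall from \cite{Ka} that a non-zero modular form modulo $\ell$, of level prime to $\ell$, which is killed by $q\,d/dq$ has filtration divisible by $\ell$. It follows that $f$ is $\ell$-integral. Indeed, otherwise a multiple of $f$ would reduce to a non-zero form of filtration $2$ killed by $q\,d/dq$.

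Put $k=(\ell+1)/2$. We have $\vartheta=1+2\sum_n\sum_{d\mid n}(\frac d\ell)q^n$ and $(\frac d\ell)\equiv d^{k-1}$. The class number congruence gives $B_k\equiv-1/2\pmod\ell$. So $\vartheta$ is congruent to the Eisenstein series $E_k$ of level one, and
$$2\Theta\equiv E_k(z)E_k(Mz)\pmod\ell .$$
The right side has weight $\ell+1$ and level $M$. Consider the form
$$E_k(z)E_k(Mz)-2E_{\ell-1}(z)f(z)\pmod\ell .$$
It is killed by $q\,d/dq$. If it were non-zero, its filtration would be $2$ or $\ell+1$. So it is zero. Since $E_{\ell-1}$ is the Hasse invariant, we obtain
\begin{equation}\label{vanish}
E_k(E)\,E_k(E/H)=0
\end{equation}
for every supersingular elliptic curve $E/\overline\F_\ell$ and every cyclic subgroup $H$ of order $M$.

Give each elliptic curve the mass $2/\#\mathrm{Aut}(E)$. The supersingular curves have total mass $(\ell-1)/12$. The zeros of $E_k$ have mass $k/12$, counted with multiplicity. Since $\ell\equiv1\pmod3$, we have $3\nmid k$. So $E_k$ vanishes at the curve of invariant $0$, which is ordinary and has mass $1/3$. The supersingular zeros therefore have mass at most
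$$\frac k{12}-\frac13=\frac{\ell-7}{24}<\frac12\cdot\frac{\ell-1}{12}.$$
Hence the pairs $(E,H)$ with $E_k(E)=0$ carry less than half of the mass of all supersingular pairs. By the involution $w_M$, so do the pairs with $E_k(E/H)=0$. This contradicts (\ref{vanish}). $\Box$

\subsection{The formal immersion}

We use two known results on a newform $g$ of weight $2$ and level $M\ell$, with associated abelian variety $A_g$.

\begin{itemize}
\item Suppose that the $g$-eigenvector in $\C[\Sigma]$ has non-zero coefficient at $e$. As $L$ has class number one, this coefficient is, up to a non-zero factor, the period of an automorphic form along the torus $L^*$. Waldspurger's theorem \cite{Wa} (see also \cite{Gr}) then gives $L(g,1)L(g\otimes(\frac{\cdot}{\ell}),1)\neq0$.
\item If this non-vanishing holds for all conjugates of $g$, then $A_g(L)$ is finite. This is due to Kolyvagin--Logachev and Kato \cite[Cor.~14.3]{Kato}.
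\end{itemize}

Assume that $e$ is also represented by a surface over $\F_\ell$, and let $x,y$ be as in {\bfseries D}. If $P\in X(L)$ reduces to $e$, then $x(P)$ and $y(P)$ are uniformizers of $W[\sqrt{-\ell}]$.

\begin{theorem}\label{imm}
Let $P,Q\in X(L)$ both reduce to $e$. If $x(P)/x(Q)\equiv1\pmod\gl$, then $P=Q$.
\end{theorem}

{\em Proof: } Let $T$ be as in proposition \ref{hecke}. We first construct an $\ell$-new differential $\omega\in H^0(\cX_W,\omega_{\cX/W})$ with $\Res\,\omega=Te$.

If $\ell\mid D$, then $T$ kills the Brandt module of level $M$. So $Te\in\Lambda$, and $\omega$ exists by {\bfseries C}.

If $\ell\nmid D$, put $\mathcal E=\sum_{e'\in\Sigma}(2/\#R_{e'}^*)\,e'$. By Eichler's mass formula its degree is $\frac{\ell-1}{12}\prod_{p\mid M}(p-1)$. This is an $\ell$-adic unit, because the primes dividing $M$ are non-residues modulo $\ell$. So $e-\mathcal E/\deg\mathcal E$ lies in $\Lambda$, and it is the residue of an integral differential $\omega_1$. Put $\omega=T\omega_1$. The operator $T$ kills the $\ell$-old differentials. It also kills $\mathcal E$, whose eigenvalues are those of an Eisenstein series of level $M$. Thus $\omega$ has the required properties.

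The module $\C[\Sigma]$ has an orthogonal basis of eigenvectors. Let $S$ be the set of newforms of level $M\ell$ whose eigenvector has non-zero coefficient at $e$. It is stable under Galois conjugation. Since $T$ kills all systems of eigenvalues of level $M$, the element $Te$ lies in the sum of the eigenspaces of the forms in $S$. The map $\Res$ is injective on $\ell$-new differentials, so the same is true of $\omega$.

By \cite{Ri1}, $\omega$ therefore comes from a quotient of the Jacobian of $X$ which is isogenous over $\Q$ to a product of varieties $A_g$ with $g\in S$. This quotient has finitely many $L$-points. Hence the $\ell$-adic abelian integral $\int_Q^P\omega$ vanishes.

On the annulus above $e$ we can write
$$\omega=\Big(c_0+\sum_{n\geq1}c_nx^n+\sum_{n\geq1}c_{-n}y^n\Big)\frac{dx}x,\qquad c_n\in W .$$
Up to sign, $c_0$ is the coefficient of $e$ in $Te$, so it is a unit. Substitute $x=x(Q)(1+s)$ and $y=y(Q)(1+s)^{-1}$. On the disc $|s|<1$ we get $\omega=\sum_{n\geq0}b_ns^n\,ds$, with $b_n$ integral and $b_0$ a unit. The point $P$ lies in this disc, and $|s(P)|\leq|\ell|^{1/2}$. Thus
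$$0=\int_Q^P\omega=s(P)\Big(b_0+\sum_{n\geq1}\frac{b_n\,s(P)^n}{n+1}\Big).$$
All the terms of the last sum have absolute value less than one. So $s(P)=0$. $\Box$

\section{The reducible primes and the images of Galois}

\subsection{The position of the moduli point}

We return to the notation and hypotheses of section 3.

\begin{proposition}\label{kill}
If $\ell\in\{19,43,67,163\}$, then $\psi(\ell)\neq1$.
\end{proposition}

{\em Proof: } Suppose that $\psi(\ell)=1$. The constituents of $A'[\ell]$ as a $G_L$-module are $\alpha$ and $\kappa\alpha^{-1}$. If $\ell\nmid D$, it follows that $U_\ell/\ell U_\ell$ has a stable line. So in all cases $A'$ has an $\cO$-stable subgroup of order $\ell^2$ defined over $L$, and we get a point $P\in X(L)$. We show in three steps that $P$ is a CM point. This contradicts $\End^0_\qbar(A)=B$.

\medskip
{\em The node.} By lemma \ref{atl}, a quadratic twist of $A'$ over $L_\gl$ has good reduction $\bar A/\F_\ell$, and its Frobenius endomorphism satisfies $\pi^2=-\ell$. By {\bfseries A}, $P$ reduces to a node $e$, and $\pi\in R_e$.

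We claim that $(1+\pi)/2\in R_e$. If $D$ is even, this holds because $R_e\otimes\Z_2$ is the maximal order of a division algebra. If $D$ is odd, then $\pi^2=1$ on $\bar A[2]$, and $\pi^3=1$ on $\bar A[2]$ by lemma \ref{two}. So $\pi$ is the identity on $\bar A[2]$, and the claim holds again. Thus $\cO_L\subset R_e$, and $R_e^*=\{\pm1\}$ by lemma \ref{order}.

\medskip
{\em The CM points.} The involution $w_\ell$ fixes $e$ and interchanges its branches. As $\ell$ is odd, it has a fixed point $Q$ on the annulus above $e$. The surface at $Q$ has an $\cO$-linear endomorphism with kernel $C$. This endomorphism reduces to $\pm\pi$, so it is the identity on the $2$-torsion. Hence $Q$ has complex multiplication by $\cO_L$, and $C$ is the kernel of $\sqrt{-\ell}$.

By Shimura's reciprocity law \cite{Sh}, $Q$ is defined over the Hilbert class field of $L$, which is $L$. Its conjugate $\bar Q$ is also a CM point reducing to $e$. Since $x(Q)$ is a uniformizer of $W[\sqrt{-\ell}]$, we have $x(\bar Q)/x(Q)\equiv-1\pmod\gl$.

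\medskip
{\em The disc.} Let $\xi\in\F_{\ell^2}^*$ be the residue of $x(P)/x(Q)$. Pull back the universal deformation of $\bar A$ to $P$ and to $Q$. Let $\alpha_P$ and $\alpha_Q$ be the characters by which $\Gal(\overline L_\gl/L_\gl)$ acts on the two subgroups $C$.

The character $\alpha_P$ is a quadratic twist of $\alpha$ or of $\kappa\alpha^{-1}$. So it takes values in $\F_\ell^*$, and $\alpha_P^2=\kappa$ because $\psi(\ell)=1$. At $Q$, Galois acts on the $\ell$-adic Tate module through a character with values in $\cO_{L,\gl}^*$ whose norm is the cyclotomic character. Its reduction modulo $\gl$ is $\alpha_Q$. So $\alpha_Q$ also takes values in $\F_\ell^*$ and satisfies $\alpha_Q^2=\kappa$. Therefore $\eta=\alpha_P/\alpha_Q$ satisfies $\eta^2=1$.

If $\ell\nmid D$, the non-zero points of $C_0$ are the solutions of $Z^{\ell-1}=x$. So $\eta$ is unramified and sends Frobenius to $\xi$. Hence $\xi=\pm1$.

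If $\ell\mid D$, we pass to the unramified quadratic extension $k$ of $L_\gl$. The non-zero points of $C$ are the solutions of $Z_0^{\ell^2-1}=x'^{\,\ell}y'$. So $\eta|_{G_k}$ is unramified, and its value at Frobenius is conjugate to $\xi^{\ell-1}$. An unramified quadratic character of $L_\gl$ is trivial on $G_k$, so $\xi^{\ell-1}=1$. Moreover $P$ and $Q$ are defined over $L_\gl$, and Frobenius interchanges $x$ and $y$ up to units. Thus $\xi^\ell$ is the residue of $y(P)/y(Q)$, which is $\xi^{-1}$. Again $\xi=\pm1$.

Theorem \ref{imm} now gives $P=Q$ or $P=\bar Q$. $\Box$

\subsection{Proof of theorem \ref{main}}

Let $\ell\geq5$. We only use that $A[\ell]$ has a subquotient of order $\ell$. By proposition \ref{six}, $\ell\in\{7,19,43,67,163\}$. The primes $19$ and $163$ are excluded by lemma \ref{cubic}(2) and proposition \ref{kill}.

For the three remaining primes, propositions \ref{six} and \ref{kill} show that $\psi\neq1$. Assertion (1) follows from propositions \ref{parity} and \ref{char}. Assertion (2) follows from lemma \ref{cubic}(1). $\Box$

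\medskip
{\em Remark.} For $\ell=43$ or $67$ the only case left open is $\psi(\ell)\neq1$. The point $P$ then lies on the same annulus as $Q$, but $\xi$ has order $3$ or $6$, so that theorem \ref{imm} does not apply.

\subsection{Proof of corollary \ref{image}}

(1) Suppose that $\rer$ is reducible over $\overline\F_\ell$. By proposition \ref{parity}, $\ell$ ramifies in $L$. If $\ell$ were inert in $F$, then $B\simeq(\frac{d,m}{\Q})$ would be ramified at $\ell$. So $\lambda$ has residue field $\F_\ell$. Complex conjugation has distinct eigenvalues in $\F_\ell$, so $\rer$ is already reducible over $\F_\ell$. The proof of theorem \ref{main} now applies.

(2) Suppose that $\rer$ is not induced from a quadratic field. By (1), its restriction to $G_L$ is absolutely irreducible, and so this restriction is realized on $U_\ell/\ell U_\ell$. By Dickson's classification there are two cases.

In the first case the image of $\rer$ has order divisible by $\ell$. Then the image of $G_L$ contains $\SL_2(\F_\ell)$, and hence $\SL_2(\Z_\ell)$ by \cite[IV.3.4]{Se}.

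In the second case the projective image is $A_4$, $S_4$ or $A_5$. Then the projective image of $I_\ell$ is cyclic of order at most $5$. By lemma \ref{orders}, $A$ acquires good reduction over an extension of $\Q_\ell^{\mathrm{nr}}$ which contains $L$ and has degree at most $12$. So there is an extension of degree at most $60<\ell-1$ over which $A'$ has good reduction and Galois acts on $A'[\ell]$ by scalars.

By Raynaud's uniqueness theorem \cite[Thm.~3.3.3]{Ra}, the finite flat group scheme $A'[\ell]$ is then the fourth power of a group scheme of order $\ell$. The tangent space of its special fibre has dimension $0$ or $4$. But it is the tangent space of an abelian surface, so the second case does not occur. $\Box$

\end{document}
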